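\documentclass[english]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemme}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{On countable models of dp-minimal ordered theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct dp-minimal ordered theories which have few countable models, but whose models are hard to tell apart. For every countable ordinal $\alpha$, there is a weakly o-minimal theory with exactly $\aleph_0$ countable models, two of which satisfy the same sentences of quantifier rank $\alpha$ without being isomorphic. In particular, Martin's conjecture on countable models is false.
\end{abstract}

\section*{Introduction}

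Vaught's conjecture \cite{Va} states that a complete countable theory $T$ with fewer than $2^{\aleph_0}$ countable models has only countably many. Martin proposed a stronger statement (see \cite{Wa}). Let $L_1(T)$ be the smallest fragment of $L_{\omega_1,\omega}$ containing the first-order formulas and the conjunction of each complete type of $T$. \emph{Martin's conjecture} is that if $T$ has fewer than $2^{\aleph_0}$ countable models, then each of them is determined up to isomorphism by its $L_1(T)$-theory. In other words, the analysis by which Morley \cite{Mo} bounds the number of models should stop after its first step. This was verified by Wagner \cite{Wa} for linear orders and by Bouscaren \cite{Bo} for $\omega$-stable theories. Gao \cite{Ga} refuted a strengthening of it, which has an additional clause about theories with many models. We know of no earlier counterexample to the conjecture itself; see \cite{PT} for a survey. A related bound on Scott ranks, for infinitary sentences, is conjectured by Gonzalez and Montalb\'an in \cite{GM}.

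Most of the unstable theories for which these questions have been answered are ordered. Rubin \cite{Ru} proved Vaught's conjecture for colored linear orders, Steel \cite{St} for trees, and Mayer \cite{Ma} for o-minimal theories, where her classification also gives Martin's conjecture. All those theories are dp-minimal. For colored orders and trees this is shown by Simon in \cite{Si}, where he asks how much of o-minimality survives in dp-minimal ordered structures. Concerning countable models, the evidence so far was positive: Kulpeshov \cite{Ku} proved Vaught's conjecture for weakly o-minimal theories of finite convexity rank, and Moconja and Tanovi\'c \cite{MT} proved Martin's conjecture for a broad class of weakly quasi-o-minimal theories.

We show that Martin's conjecture fails, and that it does so already for weakly o-minimal theories. Moreover, it cannot be repaired by allowing more steps: no countable ordinal bounds the Scott ranks of the countable models of weakly o-minimal theories with countably many countable models (Theorem \ref{main}).

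The construction starts from Ehrenfeucht's example, a dense order $\Gamma$ with an increasing sequence of constants. (The use of dense trees in such examples goes back to Peretyat'kin \cite{Pe}.) We take $\Gamma$ as the set of values of ultrametric spaces $X_0,X_1,\ldots$ and name a Cauchy sequence in each of them. If the constants are cofinal in $\Gamma$, each sequence has at most one limit. Projections $X_{k+1}\to X_k$ ensure that the set of $k$ for which the limit exists is an initial segment, so there are only countably many possibilities. Now let points carry labels which cannot be read off from nearby points. When all the limits exist, their labels spell out a Cauchy sequence in a new space. No finite tuple determines that sequence, and no type says whether it converges. This can be repeated along any countable ordinal.

\medskip

Section 1 contains the definitions and a lemma on ordered ultrametric spaces. In section 2 we define a many-sorted theory and show that it eliminates quantifiers. We classify its countable models in section 3. In section 4, we code it in a one-sorted weakly o-minimal theory. The coding puts structure on the levels of a tree, an idea that appears in the $\aleph_0$-categorical examples of Herwig, Macpherson, Martin, Nurtazin and Truss \cite{HM}.

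\section{Preliminaries on equivalence and ultrametric orders}

Languages are countable and possibly many-sorted. Substructures may have empty sorts.

\begin{defi}
Let $a$ and $b$ be finite tuples from models $M$ and $N$ of a complete theory. We write $(M,a)\equiv_0(N,b)$ if $a$ and $b$ have the same complete type. For $\alpha>0$, we write $(M,a)\equiv_\alpha(N,b)$ if for every $\beta<\alpha$ and every finite tuple $c$ from $M$, there is $d$ from $N$ such that $(M,ac)\equiv_\beta(N,bd)$, and similarly with $M$ and $N$ exchanged. If this holds for the empty tuples, $M$ and $N$ are \emph{$\alpha$-equivalent}.
\end{defi}

By induction on formulas, $\alpha$-equivalent models satisfy the same sentences of $L_{\infty,\omega}$ of quantifier rank at most $\alpha$. This remains true if conjunctions of complete types are counted as atomic formulas. With that convention, every formula of $L_1(T)$ has finite rank. Therefore $\omega$-equivalent models of $T$ have the same $L_1(T)$-theory.

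We call a definable linear order $Y$ \emph{weakly o-minimal} if, in every model, each definable subset of $Y$ is a finite union of convex sets. A one-sorted ordered theory is weakly o-minimal if its universe is. It is then dp-minimal (see \cite[Section 1]{Si}). The following is well known.

\begin{lemme}\label{convex}
A definable linear order $Y$ is weakly o-minimal if and only if, over every finite set containing the parameters of $Y$, each complete type in $Y$ has a convex set of realizations.
\end{lemme}
\begin{proof}
If a definable set has finitely many convex components, they are definable over the same parameters. This gives one direction. If $D$ has infinitely many, then by Ramsey's theorem and compactness there are $x<y<x'$ such that $x,x'\in D$ have the same type over the parameters of $D$, and $y\notin D$.
\end{proof}

\begin{defi}
Let $\Lambda$ be a linear order, and let $\infty$ be above $\Lambda$. A \emph{$\Lambda$-space} is a linear order $X$ with a symmetric map $v:X^2\to\Lambda\cup\{\infty\}$ such that $v(x,y)=\infty$ exactly when $x=y$, and
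\[v(x,z)=\min(v(x,y),v(y,z))\quad\text{whenever } x\leq y\leq z.\]
The \emph{position} of $x$ over a set $F$ consists of the order relations between $x$ and the points $a\in F$, together with the values $v(x,a)$. A \emph{position over $F$} is a $\Lambda$-space $F\cup\{x\}$ extending $F$, with $x\notin F$.
\end{defi}

In a $\Lambda$-space, $v(x,z)\geq\min(v(x,y),v(y,z))$ holds for all triples, and the balls $\{x:v(a,x)>\lambda\}$ and $\{x:v(a,x)\geq\lambda\}$ are convex. We will often use that
\begin{equation}\tag{$*$}
\text{if } v(a,x)<v(a,b),\text{ then } v(b,x)=v(a,x),\text{ and } x<a\iff x<b.
\end{equation}

\begin{lemme}\label{addpoint}
Let $X$ be a $\Lambda$-space, $F\subseteq X$ finite and non-empty, and $F\cup\{x\}$ a position over $F$. Let $a\in F$ be a neighbor of $x$ for which $\lambda=v(a,x)$ is maximal. Then the position extends to a position over $X$ in which
\[v(x,y)=\min(\lambda,v(a,y))\quad\text{for all }y\in X.\]
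\end{lemme}
\begin{proof}
By symmetry, assume $a<x$. Insert $x$ immediately to the right of the ball $D=\{y\in X:v(a,y)>\lambda\}$, and define $v$ by the formula. This agrees with the given position on points $y\leq a$ of $F$. If $y\in F$ is above $x$, then $v(a,y)=\min(\lambda,v(x,y))=v(x,y)\leq\lambda$, so it also agrees on $y$.

We check the axiom for a triple containing $x$. If the triple does not meet $D$, replacing $x$ by $a$ changes nothing. If it contains $d\in D$ and $y\in X\setminus D$, then $y$ is at one end and $v(y,d)=v(y,x)\leq\lambda=v(d,x)$. If it is $d<d'<x$ with $d,d'\in D$, then $v(d,x)=v(d',x)=\lambda<v(d,d')$.
\end{proof}

\section{A theory of Cauchy sequences}

Fix a countable ordinal $\alpha\geq 1$ and set $\theta=\omega\alpha+\omega$. Call $\mu<\theta$ \emph{initial} if it is $0$ or a limit ordinal. The \emph{block} $\mu$ is then the interval $[\mu,\mu+\omega)$.

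We first decide which spaces will carry the labels that spell out each Cauchy sequence. Fix an injection $\iota:\theta\to\omega$. For a limit ordinal $\mu<\theta$, consider the ordinals $\eta<\mu$ such that $\iota(\mu)<\iota(\eta)$, and $\iota(\eta)<\iota(\zeta)$ for all $\zeta\in(\eta,\mu)$. The map $\iota$ is increasing on them. They are cofinal in $\mu$: if $\xi<\mu$ is large enough, the element of $[\xi,\mu)$ on which $\iota$ is least is one of them. We enumerate them as $\mu[0]<\mu[1]<\cdots$. The ordinal $\mu[n]$ determines $\mu$ and $n$, since $\mu$ is the first ordinal above it with a smaller value of $\iota$. For $\xi<\theta$, set
\[F(\xi)=\{\nu[n]:\nu[n]\leq\xi<\nu\},\qquad F^-(\xi)=F(\xi)\setminus\{\xi\}.\]

\begin{lemme}\label{ladder}
\begin{enumerate}
\item Each $F(\xi)$ is finite, $F^-(0)=\emptyset$ and $F^-(\xi+1)=F(\xi)$.
\item If $\mu$ is a limit and $\nu[n]\in F^-(\mu)$, then $\iota(\nu)<\iota(\mu)$ and $\nu[n]<\mu[0]$. Hence $F^-(\mu)\subseteq F^-(\xi)$ whenever $\mu[0]\leq\xi<\mu$.
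\end{enumerate}
\end{lemme}
\begin{proof}
If $\eta\in F(\xi)$, then $\iota(\eta)\leq\iota(\xi)$. The rest of (1) is clear. In (2), we have $\nu[n]<\mu<\nu$, so $\iota(\nu)<\iota(\nu[n])<\iota(\mu)$. As $\iota$ is larger than $\iota(\mu)$ on $[\mu[0],\mu)$, the ordinal $\nu[n]$ is not in that interval.
\end{proof}

Our language has a sort $\Gamma\cup\{\infty\}$, and we call the elements of $\Gamma$ \emph{levels}. For each $\xi<\theta$ it has two more sorts, whose elements are the \emph{plain} and the \emph{marked points} of a set $X_\xi$. We describe the symbols together with the axioms.

\begin{itemize}
\item[(A1)] $\Gamma$ is linearly ordered, with constants $\gamma_0<\gamma_1<\cdots$, and each $X_\xi$ is a $\Gamma$-space.
\item[(A2)] There are maps $\pi:X_{\xi+1}\to X_\xi$ sending plain points to plain points and marked points to marked points.
\end{itemize}

For $\mu$ initial, $x\in X_{\mu+n}$ and $k\leq n$, write $x^k=\pi^{n-k}(x)\in X_{\mu+k}$. For plain points $a\in X_{\mu+n}$ and $b\in X_{\mu+n+1}$, write $a\lhd b$ if
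\[a^k<b^k\quad\text{and}\quad v(a^k,b^k)=\gamma_{n+1}\quad\text{for all }k\leq n.\]
A \emph{seed} in the block $\mu$ is a sequence $s=(s_n)_{n<\omega}$ of plain points $s_n\in X_{\mu+n}$ with $s_n\lhd s_{n+1}$. It gives a sequence $(s_n^k)_{n\geq k}$ in each $X_{\mu+k}$.

\begin{itemize}
\item[(A3)] There are constants $s_{0,n}$, $n<\omega$, forming a seed $s_0$ in the block $0$.
\end{itemize}

The labels will be finite pieces of seeds. For $\mu$ initial, the language has a map $\pi$ from $X_\mu$ to tuples indexed by $F^-(\mu)$, given by finitely many function symbols. Let $F$ be one of the sets $F(\xi)$ or $F^-(\xi)$. A \emph{record} on $F$ is a tuple $r=(r_\eta)_{\eta\in F}$, where $r_{\nu[n]}$ is a plain point of $X_{\nu+n}$, such that
\[r_{\nu[n]}\lhd r_{\nu[n+1]}\ \text{ if }\nu[n+1]\in F,\qquad \pi(r_{\nu[0]})=r|F^-(\nu)\ \text{ if }\nu[0]\in F.\]
The last condition makes sense by Lemma \ref{ladder}. For two records on the same set, put $v(r,r')=\gamma_0$ if $r\neq r'$, and $v(r,r)=\infty$.

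\begin{itemize}
\item[(A4)] If $\mu$ is initial and $x\in X_\mu$, then $\pi(x)$ is a record on $F^-(\mu)$.
\item[(A5)] For every $\xi$ and all $x,y\in X_\xi$, we have $v(\pi x,\pi y)\geq v(x,y)$.
\item[(A6)] Each marked point $x\in X_\xi$ has a record $c(x)$ on $F(\xi)$, again given by function symbols. Its restriction to $F^-(\xi)$ is $c(\pi x)$ if $\xi$ is a successor, and $\pi(x)$ if $\xi$ is initial.
\end{itemize}

Let $T_0$ be the universal theory given by (A1)--(A6). The \emph{datum} of a point $x$ consists of its sort, its \emph{base} $\pi(x)$ and, if it is marked, the record $c(x)$. A possible datum is \emph{admissible} if it obeys (A2), (A4) and (A6).

Say that a sort \emph{refers} to the sorts which occur in the data of its points. Each sort refers to finitely many others. A marked sort refers only to plain sorts and to the preceding marked sort of its block. A plain sort of the block $\mu$ refers only to the preceding plain sort of its block, or to plain sorts of blocks $\nu$ with $\iota(\nu)<\iota(\mu)$. So there is no infinite chain of references. It follows that the closure of a finite set of points under taking data is finite, and can be enumerated so that each point comes after the points in its datum.

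The theory $T$ consists of $T_0$, the axiom that $\Gamma$ is dense without endpoints, and the following scheme.

\begin{itemize}
\item[(E)] Take an admissible datum for a point of $X_\xi$, with base $u$, a finite set $F\subseteq X_\xi$, and a position $F\cup\{x\}$ such that $v(u,\pi a)\geq v(x,a)$ for all $a\in F$. Then some point of $X_\xi$ has that datum and that position.
\end{itemize}

A level is \emph{standard} if it is below some $\gamma_n$. A model of $T_0$ is standard if all its levels are. A point $x\in X_{\mu+k}$ is a \emph{limit} of a seed $s$ in the block $\mu$ if $v(x,s_n^k)\geq\gamma_{n+1}$ for all $n\geq k$.

\begin{lemme}\label{limits}
Let $s$ be a seed in the block $\mu$ of a model of $T_0$, and let $x,y\in X_{\mu+k}$.
\begin{enumerate}
\item If $v(y,s_n^k)<\gamma_{n+1}$, then $y$ has the same position with respect to $s_n^k$, to each $s_m^k$ with $m>n$, and to each limit of $s$ in $X_{\mu+k}$.
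\item If $x$ is a limit of $s$, then $s_n^k<x$ and $v(s_n^k,x)=\gamma_{n+1}$ for all $n\geq k$. Also $y$ is a limit of $s$ if and only if $v(x,y)$ is above all standard levels.
\item If $x$ is a limit of $s$, then $\pi(x)$ is a limit of $s$ if $k>0$, and $\pi(x)=\pi(s_0)$ if $k=0$, where $s_0$ is the first term of $s$.
\end{enumerate}
\end{lemme}
\begin{proof}
We have $v(s_n^k,s_m^k)=\gamma_{n+1}$ for $m>n$, so (1) follows from $(*)$. The first part of (2) is (1) applied to the point $s_n^k$ and the index $n+1$, and the second part is the ultrametric inequality. Finally, (3) follows from (A5), since $v(x,s_0)=\gamma_1>\gamma_0$ when $k=0$.
\end{proof}

In particular, in a standard model, a seed has at most one limit in each space.

\begin{lemme}\label{exist}
Let $A$ be a countable standard model of $T_0$. Then $A$ extends to a countable standard model of $T$ in which no new point is a limit of a seed contained in $A$.
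\end{lemme}
\begin{proof}
We meet the countably many requirements one at a time. Standard levels can be added freely. Consider an instance of (E). If $X_\xi$ is empty, just add a point with the given datum. Otherwise we may assume that $F\neq\emptyset$, by choosing any $a\in X_\xi$ and a level $\lambda\leq v(u,\pi a)$ and requiring $a<x$ and $v(a,x)=\lambda$. Now add $x$ as in Lemma \ref{addpoint}, with the given datum. Axiom (A5) is preserved, because for $y\in X_\xi$,
\[v(u,\pi y)\geq\min(v(u,\pi a),v(\pi a,\pi y))\geq\min(\lambda,v(a,y))=v(x,y).\]
As $v(x,y)\leq\lambda$ for all old points $y$ and $\lambda$ is standard, $x$ is not a limit of a seed contained in $A$.
\end{proof}

\begin{prop}\label{qe}
The theory $T$ is consistent, complete and eliminates quantifiers.
\end{prop}
\begin{proof}
The axioms determine the structure formed by the $\gamma_n$ and the points $s_{0,n}^k$, and it is a standard model of $T_0$. So $T$ is consistent by Lemma \ref{exist}, and completeness will follow from quantifier elimination.

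Let $M,N\models T$, with $M$ countable and $N$ $\aleph_1$-saturated, and let $f$ embed a substructure of $M$ into $N$. We extend $f$ to $M$. First extend it to all the levels, using that $\Gamma(N)$ is an $\aleph_1$-saturated dense order without endpoints. Then add the points one at a time, each after the points in its datum. At each step, (E) and saturation provide a point of $N$ with the required datum and position.
\end{proof}

\begin{cor}\label{fibers}
The sort of levels is weakly o-minimal. So is the set of all points of $X_\xi$ having a given datum.
\end{cor}
\begin{proof}
The first statement is immediate from quantifier elimination. If $x$ ranges over the points with a given datum, then every term in $x$ is $x$, a constant, or of the form $v(x,b)$. Comparing $x$ with $b$, or $v(x,b)$ with a level, defines a boolean combination of convex sets. By $(*)$, the condition $v(x,b)<v(x,b')$ defines the ball $v(x,b')>v(b,b')$.
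\end{proof}

\section{Countable models}

We show that $T$ has only countably many countable models, and then that the last ones are $\alpha$-equivalent. All the proofs go by back-and-forth over substructures of the following kind.

\begin{defi}
A \emph{thin} structure is a model $A$ of $T_0$ with a choice of at most one seed in each block, called the seeds of $A$, such that:
\begin{itemize}
\item $A$ has only finitely many levels besides the $\gamma_n$;
\item each $X_{\mu+k}(A)$ has only finitely many points besides the points $s_n^k$, where $s$ is the seed chosen in the block $\mu$, if there is one.
\end{itemize}
\end{defi}

Assume that $A'$ is generated by a thin substructure $A$ and finitely many elements. Then $A'\setminus A$ contains finitely many points, and by Lemma \ref{limits}, finitely many levels. So $A'$ is thin, with the same seeds. One passes from $A$ to $A'$ through substructures, one element at a time, by adding first the levels and then the points, each after the points in its datum.

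\begin{lemme}\label{extend}
Let $M,N\models T$, let $A\subseteq M$ be thin and let $f:A\to N$ be an embedding. Let $A'\subseteq M$ be finitely generated over $A$. Assume that the levels of $A'\setminus A$ are standard and that no point of $A'\setminus A$ is a limit of a seed of $A$. Then $f$ extends to $A'$.
\end{lemme}
\begin{proof}
We may assume that $A'\setminus A$ has one element. If it is a standard level, then $A$ has finitely many levels below it and a least one above it, and we use that $\Gamma(N)$ is dense without endpoints.

Assume it is a point $x\in X_{\mu+k}$. If $A$ has no seed in the block $\mu$, let $F=X_{\mu+k}(A)$. If $A$ has the seed $s$ there, pick $n\geq k$ with $v(x,s_n^k)<\gamma_{n+1}$, and let $F$ be $X_{\mu+k}(A)$ without the points $s_m^k$, $m>n$. In both cases $F$ is finite. By (E), there is a point of $N$ whose datum and whose position over $f(F)$ are the images of those of $x$. By Lemma \ref{limits}(1), it also has the right position over the points $f(s_m^k)$.
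\end{proof}

\begin{prop}\label{nonstandard}
There are at most countably many countable models of $T$ which are not standard.
\end{prop}
\begin{proof}
To such a model $M$, associate the set $K$ of all $k<\omega$ for which the named seed $s_0$ has a limit in $X_k$. It is an initial segment of $\omega$ by Lemma \ref{limits}(3). Record also whether $M$ has a least non-standard level. We show that two countable non-standard models $M$ and $N$ with the same invariants are isomorphic.

Consider the isomorphisms $f:A\to B$ between finitely generated substructures of $M$ and $N$ which, if there are least non-standard levels, send one to the other. There is at least one such $f$. The structure $A$ is thin, with $s_0$ as its only seed. We have to extend $f$ to a substructure $A\cup\{x\}$, and Lemma \ref{extend} leaves two cases.

\emph{The element $x$ is a non-standard level.} There are finitely many of those in $A$. If one of them is below $x$, we use that $\Gamma(N)$ is dense without endpoints. Otherwise $M$ has no least non-standard level, hence neither does $N$. Send $x$ to a non-standard level below all those of $B$.

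\emph{The element $x$ is a limit of $s_0$ in $X_k$.} Let $F$ be the finite set of limits of $s_0$ in $X_k(A)$. It is enough to find a limit $x'$ of $s_0$ in $N$ with the right datum and the right position over $f(F)$. Indeed, its position over the other points of $B$ is then given by Lemma \ref{limits}(1). If $F\neq\emptyset$, take $x'$ given by (E); it is a limit by Lemma \ref{limits}(2). If $F=\emptyset$, take any limit $y\in X_k(N)$, which exists as $k\in K$. By Lemma \ref{limits}, the value $v(f(\pi x),\pi y)$ is above all standard levels, so there is a non-standard level $\lambda\leq v(f(\pi x),\pi y)$. Then (E) gives a point $x'$ with the right datum and with $v(x',y)=\lambda$. It is a limit of $s_0$.
\end{proof}

We turn to standard models. For $\xi\leq\theta$, we define a standard structure $W_\xi$. Its levels are the $\gamma_n$, and its points are:
\begin{itemize}
\item plain points $s_{\mu,n}^k\in X_{\mu+k}$, $k\leq n$, for all $\mu$ and $n$ such that $\mu=0$ or $\mu[n]<\xi$;
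\item a marked point $w_\zeta\in X_\zeta$ for each $\zeta<\xi$.
\end{itemize}
In $X_{\mu+k}$, the points $s_{\mu,n}^k$ increase with $n$, and $w_{\mu+k}$ comes last if it is present. The value of $v$ between $s_{\mu,n}^k$ and any larger point is $\gamma_{n+1}$. The projections are $\pi(s_{\mu,n}^{k+1})=s_{\mu,n}^k$ and $\pi(w_{\zeta+1})=w_\zeta$. Write $s_{\mu,n}=s_{\mu,n}^n$ and $r_{\mu[n]}=s_{\mu,n}$. We set $\pi(x)=r|F^-(\mu)$ for $x\in X_\mu$ with $\mu$ initial, and $c(w_\zeta)=r|F(\zeta)$. By Lemma \ref{ladder}, the required coordinates of $r$ are present.

One checks at once that $W_\xi\models T_0$. For each initial $\mu\leq\xi$, it contains the seed $s_\mu=(s_{\mu,n})_{n<\omega}$, and $w_{\mu+k}$ is a limit of $s_\mu$ when $\mu+k<\xi$. The blocks $\mu>\xi$ contain finitely many points. So $W_\xi$ is thin. These structures form a continuous chain, and $W_0$ is generated by the constants.

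\begin{lemme}\label{length}
Let $M$ be a standard model of $T$.
\begin{enumerate}
\item There is at most one embedding of $W_\xi$ into $M$.
\item Assume that $W_\xi\subseteq M$, where $\xi$ lies in the block $\mu$. If $s_\mu$ has a marked limit in $X_\xi(M)$, then $W_{\xi+1}$ embeds into $M$.
\end{enumerate}
\end{lemme}
\begin{proof}
(1) By induction on $\zeta$, the point $w_\zeta$ must go to the unique limit of the image of its seed. For $\nu>0$, the point $s_{\nu,n}$ is a coordinate of $c(w_{\nu[n]})$.

(2) Let $w$ be the limit. By Lemma \ref{limits}(3), we have $\pi(w)=w_{\xi-1}$ if $\xi$ is a successor, and $\pi(w)=r|F^-(\xi)$ if $\xi$ is initial. In both cases, (A6) shows that $c(w)$ agrees with $r$ on $F^-(\xi)$. Set $w_\xi=w$. If $\xi$ is not of the form $\nu[n]$, we are done.

If $\xi=\nu[n]$, let $s_{\nu,n}$ be the remaining coordinate of $c(w)$. The only points of $W_\xi$ in the block $\nu$ are the $s_{\nu,m}^k$ with $m<n$. As $c(w)$ is a record, we have $\pi(s_{\nu,0})=r|F^-(\nu)$, and $s_{\nu,n-1}\lhd s_{\nu,n}$ if $n>0$. In the latter case $\pi(s_{\nu,n}^0)=\pi(s_{\nu,n-1}^0)$ by (A5). So the new points have the positions and the data prescribed in $W_{\xi+1}$.
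\end{proof}

By (1) and continuity, there is a largest $\xi\leq\theta$ such that $W_\xi$ embeds into $M$. We call it the \emph{length} of $M$, and regard $W_\xi$ as a substructure of $M$. It is an isomorphism invariant.

\begin{prop}\label{standard}
There are only countably many countable standard models of $T$. Every $\xi\leq\theta$ is the length of one of them.
\end{prop}
\begin{proof}
The second statement follows from Lemma \ref{exist} applied to $W_\xi$.

Let $M$ be a countable standard model of length $\xi$. We look for the limits in $M$ of the seeds of $W_\xi$ which are not already in $W_\xi$. By uniqueness of limits, they can only occur if $\xi<\theta$, in spaces $X_\zeta$ with $\xi\leq\zeta<\xi+\omega$. Such a limit projects to a limit in $X_\xi$, which is plain by Lemma \ref{length}(2). It cannot project further to the marked point $w_{\xi-1}$, so $\xi$ is initial. Hence these limits are plain, and they lie in the spaces $X_{\xi+k}$, for $k$ in some initial segment $K$ of $\omega$.

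Let $W$ be the union of $W_\xi$ with these limits. By Lemma \ref{limits}, it is a thin substructure whose isomorphism type depends only on $(\xi,K)$. It contains all the limits in $M$ of its seeds. If $N$ is another countable standard model with the same pair $(\xi,K)$, then by Lemma \ref{extend}, the isomorphisms over $W$ between finitely generated extensions of $W$ in $M$ and in $N$ form a back-and-forth system. So $(\xi,K)$ determines $M$.
\end{proof}

\begin{prop}\label{equiv}
Any two standard models of $T$ of length at least $\omega\alpha$ are $\alpha$-equivalent.
\end{prop}
\begin{proof}
Let $M$ and $N$ be such models. For $\beta\leq\alpha$, call \emph{$\beta$-map} an isomorphism over $W_{\omega\beta}$ between finitely generated extensions of $W_{\omega\beta}$ in $M$ and in $N$. We show by induction on $\beta$ that if $f$ is a $\beta$-map and $a$ is a finite tuple in its domain, then $(M,a)\equiv_\beta(N,f(a))$. The proposition follows by taking the identity of $W_{\omega\alpha}$.

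For $\beta=0$, this is quantifier elimination. Let $\beta'<\beta$ and let $c$ be a finite tuple, say from $M$. Let $A'$ be generated by $a$ and $c$ over $W_{\omega\beta'}$. Let $A$ be generated over $W_{\omega\beta'}$ by $a$ and the finitely many points of $A'\setminus W_{\omega\beta'}$ which lie in $W_{\omega\beta}$. Then $A$ is thin and contained in the domain of $f$. Its seeds are the $s_\mu$ with $\mu\leq\omega\beta'$. Their limits in $M$ are the points $w_\zeta$ with $\zeta<\omega\beta'+\omega$, and these belong to $W_{\omega\beta}$. Therefore no point of $A'\setminus A$ is such a limit. By Lemma \ref{extend}, the restriction of $f$ to $A$ extends to $A'$. The extension is a $\beta'$-map, and we conclude by induction.
\end{proof}

\section{Weakly o-minimal examples}

The spaces $X_\xi$ are not weakly o-minimal, but they are obtained from weakly o-minimal orders in finitely many steps. We show that this is enough to make them imaginary sorts of a weakly o-minimal theory.

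\begin{defi}
Let $S$ be a complete theory. A \emph{tower} for $S$ is a sequence of $\emptyset$-definable sets $Z_0,Z_1,\ldots$ of $S^{eq}$, where $Z_0$ is a singleton, with $\emptyset$-definable surjections $Z_{j+1}\to Z_j$, such that:
\begin{itemize}
\item the fibers of each surjection carry uniformly $\emptyset$-definable linear orders, all of which are weakly o-minimal;
\item every sort of $S$ is the image of some $Z_j$ under a $\emptyset$-definable partial map.
\end{itemize}
\end{defi}

\begin{lemme}\label{tower}
The theory $T$ has a tower.
\end{lemme}
\begin{proof}
It is enough to show that for each sort $Y$, any finite sequence $Z_0,\ldots,Z_j$ satisfying the first condition can be prolonged to some $Z_l$ with a $\emptyset$-definable partial map over $Z_j$ from $Z_l$ onto $Z_j\times Y$. For the sort of levels, take $Z_{j+1}=Z_j\times Y$.

For a sort $Y$ of points, we argue by induction on the relation of reference. Let $D$ be the finite product of sorts in which the data of the points of $Y$ lie. By induction, we can prolong the sequence to some $Z_l$ with a partial map over $Z_j$ onto $Z_j\times D$. Let $h:Z_l\to D$ be its second component. Define the fiber of $Z_{l+1}$ above $z\in Z_l$ to be a copy of the sort of levels, followed by the points of $Y$ with datum $h(z)$, if there are any. It is non-empty, and weakly o-minimal by Corollary \ref{fibers}. The second summands give the required map onto $Z_j\times Y$.
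\end{proof}

\begin{prop}\label{coding}
Assume that $S$ has a tower. Then there are a complete one-sorted weakly o-minimal theory $S'$ and a bijection $M\mapsto M'$ between the isomorphism types of countable models of $S$ and of $S'$, which sends $\beta$-equivalent models to $\beta$-equivalent models, for every $\beta$.
\end{prop}
\begin{proof}
We add the $Z_j$ as sorts of $S$. This changes neither the countable models nor $\beta$-equivalence, since an imaginary can be played through a tuple representing it.

\medskip
\textbf{1)} We define a theory $S^+$ with new sorts $U_j$, $j\geq 1$, and maps $\rho:U_j\to Z_j$. Write $U_z=\rho^{-1}(z)$. Each $U_z$ is linearly ordered. For $z\in Z_j$, $j\geq 0$, let $\Lambda_z\subseteq U_{j+1}$ be the ordered sum of the sets $U_{z'}$, where $z'$ runs through the fiber above $z$. In particular $U_1=\Lambda_{z_0}$ is linearly ordered, where $Z_0=\{z_0\}$. The axioms of $S^+$ are those of $S$, together with the following for $j\geq1$ and $z\in Z_j$:
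\begin{quote}
$U_z$ is a non-empty $\Lambda_z$-space in which every position over a finite subset is realized.
\end{quote}

Every countable $M\models S$ expands to a countable $M^+\models S^+$. To see this, start with the new sorts empty and meet the requirements one at a time by Lemma \ref{addpoint}. Adding a point only enlarges one of the sets $\Lambda_z$, and changes no existing value of $v$.

\medskip
\textbf{2)} Call a finite set $A\subseteq\bigcup_j U_j$ \emph{closed} if it contains $v(a,b)$ for all distinct $a,b\in A$ lying in the same $U_z$. As $n\geq 1$ points of $U_j$ give at most $n-1$ such values in $U_{j+1}$, every finite subset of $\bigcup_j U_j$ is contained in a closed set. A \emph{matching} between models $M^+$ and $N^+$ of $S^+$ is a pair $(f,g)$, where $f$ is a partial elementary map from $M$ to $N$, and $g$ is a bijection between closed sets which preserves $v$ and the orders of the $U_z$, and satisfies $\rho\circ g=f\circ\rho$.

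Let $(f,g)$ be a matching, and let $A'$ be a closed set which contains the domain of $g$ and is such that $f$ is defined on $\rho(A')$. Then $g$ extends to $A'$. Indeed, add the new elements one at a time, in decreasing order of their sorts $U_j$. When we come to $x\in U_z$, the values of $v$ between $x$ and the earlier elements of $U_z$ already have images. These lie in $\Lambda_{f(z)}$ and are ordered in the same way. So the position of $x$ is transported to a position in $U_{f(z)}$, which is realized.

This has three consequences. First, taking for $f$ an isomorphism, we see that a countable $M$ determines the countable model $M^+$ up to isomorphism. Second, the finite matchings between $\omega$-saturated models form a back-and-forth system. So matchings are elementary and $S^+$ is complete. Third, by induction on $\beta$, if $(f,g)$ is a finite matching and $f$ relates $\beta$-equivalent tuples of $M$ and $N$, then $f\cup g$ relates $\beta$-equivalent tuples of $M^+$ and $N^+$.

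\medskip
\textbf{3)} For $j\geq 1$, every element of $U_{j+1}$ is a value of $v$ on $U_j$, and $\rho$ is surjective. Hence every sort of $S^+$ is the image of a power of $U_1$ under a $\emptyset$-definable partial map. Let $M'$ be the ordered set $U_1(M^+)$, with a predicate for each $\emptyset$-definable relation, and let $S'$ be its theory. Then each model of $S'$ is the sort $U_1$ of a model of $S^+$, which it determines. So $M\mapsto M'$ is a bijection on isomorphism types of countable models, and it preserves $\beta$-equivalence by step 2.

\medskip
\textbf{4)} It remains to see that $U_1$ is weakly o-minimal. Work in a monster model of $S^+$. Let $A$ be closed, and let $C$ be a finite set in the sorts of $S$ containing $\rho(A)$ and $z_0$. By Lemma \ref{convex}, it is enough to prove the following claim for $z=z_0$:
\begin{quote}
if $z\in Z_j\cap C$, and $x<y<x'$ lie in $\Lambda_z$ with $x\equiv_{AC}x'$, then $y\equiv_{AC}x$.
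\end{quote}
We argue by downward induction on $j$. The images $t=\rho(x)$ and $\rho(x')$ have the same type over $C$, and $\rho(y)$ lies between them in the fiber above $z$. By Lemma \ref{convex}, $\rho(y)\equiv_C t$.

Assume that $t\notin\rho(A)$, which is always the case for large $j$. Then $A\cup\{x\}$ and $A\cup\{y\}$ are closed, and there is a matching which fixes $AC$ and sends $x$ to $y$.

Assume now that $t\in\rho(A)$. Then $x,y,x'$ all lie in $U_t$, and no element of $A$ lies in $[x,x']$. Let $a\in A\cap U_t$ be a neighbor of $x$ for which $v(a,x)$ is maximal. If $x$ has a neighbor $b\in A\cap U_t$ on the other side, then $v(x,b)=v(a,b)=v(x',b)$, and therefore $v(y,b)=v(a,b)$. So the positions of $x$ and $y$ over $A\cap U_t$ can differ only through the values $v(a,x)$ and $v(a,y)$. The second one lies between $v(a,x)$ and $v(a,x')$ in $\Lambda_t$. By induction, $v(a,y)\equiv_{AC}v(a,x)$.

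Moving $y$ by an automorphism over $AC$, we may thus assume that $v(a,y)=v(a,x)=\lambda$. The closure $A_1$ of $A\cup\{\lambda\}$ has no new element in $U_t$. Then $A_1\cup\{x\}$ and $A_1\cup\{y\}$ are closed, and there is a matching which fixes $A_1C$ and sends $x$ to $y$.
\end{proof}

\begin{thm}\label{main}
For every countable ordinal $\alpha$, there is a complete weakly o-minimal theory in a countable language which has exactly $\aleph_0$ countable models, two of which are $\alpha$-equivalent and not isomorphic.
\end{thm}
\begin{proof}
We may assume that $\alpha\geq 1$. By Propositions \ref{nonstandard} and \ref{standard}, the theory $T$ has exactly $\aleph_0$ countable models. Among them are standard models of lengths $\omega\alpha$ and $\omega\alpha+1$. These are not isomorphic, and they are $\alpha$-equivalent by Proposition \ref{equiv}. Now apply Lemma \ref{tower} and Proposition \ref{coding}.
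\end{proof}

\begin{cor}
Martin's conjecture is false. It fails for a weakly o-minimal, hence dp-minimal, ordered theory.
\end{cor}
\begin{proof}
Take $\alpha=\omega$ in the theorem. The two models have the same $L_1$-theory.
\end{proof}

\begin{cor}
For every countable $\alpha$, there is a weakly o-minimal theory with countably many countable models, one of which has no Scott sentence of quantifier rank at most $\alpha$.
\end{cor}

The conjecture of \cite{GM} would bound the Scott ranks of the models of such a theory by a fixed countable ordinal, so it is false as well.

\begin{rem}
The ordinal $\theta$ is built into the language, and each of our theories satisfies Vaught's conjecture. We do not know whether that conjecture holds for all weakly o-minimal theories. By Theorem \ref{main}, it cannot be proved by giving a bound on Scott ranks that is independent of the theory.
\end{rem}

\end{document}
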